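\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{On the Schur indices of finite unitary and special unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Schur indices of all irreducible characters of the unitary and special unitary groups over an arbitrary finite field. The Brauer class and the Frobenius-Schur indicator of each character are given by closed formulas.
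\end{abstract}

\maketitle

\section{Introduction}

The Schur indices of finite groups of Lie type have been studied since the 1970s. For $\mathrm{GL}_n(\F_q)$ they are all equal to $1$, see A. Zelevinsky \cite{Z}. They were computed for $\mathrm{SL}_2(\F_q)$ by G. Janusz \cite{J} and for $\mathrm{SL}_n(\F_q)$ by A. Turull \cite{T}. For the unitary groups, R. Gow \cite{Go} proved that they are at most $2$, and exact values are known for several classes of characters. The unipotent characters were treated by Z. Ohmori \cite{O1} and G. Lusztig \cite{L}. Ohmori \cite{O2} also treated a class of characters that occur with multiplicity one in a representation induced from a linear character of a maximal unipotent subgroup. The Frobenius-Schur indicators of the regular and semisimple characters are known from the work of D. Prasad \cite{P} and of B. Srinivasan and C. R. Vinroot \cite{SV}. To the best of our knowledge the general case has remained open, even for the indicator (see \cite{FV}). For the special unitary groups, the character fields were found in \cite{SFV}.

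The purpose of this paper is to solve the problem for all characters of both families. We first fix some notation. Let $q=p^f$ be any prime power and put $G_n=\UU_n(\F_q)$. Let $\Omega$ be the group of complex roots of unity of order prime to $p$. The irreducible characters $\chi_\lambda$ of $G_n$ are labelled by the families $\lambda=(\lambda_x)_{x\in\Omega}$ of partitions such that
\[
\lambda_{x^{-q}}=\lambda_x,\qquad \sum_x|\lambda_x|=n .
\]
The labelling, recalled in Section \ref{sec2}, comes with a generator $\beta$ of the cyclic group $G_1$. Writing ${}^t\mu$ for the transpose of a partition $\mu$, we attach to the $j$-th columns of $\lambda$ the numbers
\[
r_j=\sum_x({}^t\lambda_x)_j,\qquad \delta_j=\prod_x x^{({}^t\lambda_x)_j}.
\]
Thus $(r_1,r_2,\ldots)$ is a partition of $n$, and $\delta_j^{q+1}=1$. Put
\[
\kappa=\#\{i<j : r_i\text{ even},\ r_j\text{ odd}\},\qquad
\theta=(-1)^\kappa\prod_{r_j\text{ even}}\delta_j,\qquad
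h=\frac12\sum_{r_j\text{ even}}r_j .
\]

An irreducible character $\chi$ of a finite group defines a class $[\chi]$ in the Brauer group of its field of values $K=\Q(\chi)$. The Schur index of $\chi$ is the order of $[\chi]$, and the local index $m_v(\chi)$ at a place $v$ of $K$ is the order of its image over $K_v$. Let $\HH_p$ be the quaternion algebra over $\Q$ ramified exactly at $p$ and $\infty$, and let $\zeta_p$ be a primitive $p$-th root of unity. The first main result is as follows.

\begin{theorem}\label{main1}
Let $\chi=\chi_\lambda$ and $K=\Q(\chi)$. If $p=2$, then $[\chi]=\kappa\,[\HH_2\otimes K]$. If $p$ is odd, then $[\chi]$ is the class of the cyclic algebra $(K(\zeta_p)/K,\theta)$.

Explicitly, let $d\ge1$ be minimal such that $\lambda_{x^{p^d}}=\lambda_x$ for all $x$. Then $m_v(\chi)=2$ in the following cases, and $m_v(\chi)=1$ otherwise:

(i) $v$ is real and $\theta=-1$;

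(ii) $p$ is odd, $v\mid p$ and $\theta^{(p^d-1)/(p-1)}=-1$;

(iii) $p=2$, $v\mid 2$, and both $\kappa$ and $d$ are odd.
\end{theorem}

At the real places the answer depends only on two $2$-cores.

\begin{corollary}\label{FS1}
Assume that $\chi_\lambda$ is real-valued. Let $c_+$ and $c_-$ be the sizes of the $2$-cores of $\lambda_1$ and $\lambda_{-1}$, with $c_-=0$ if $p=2$. Then the Frobenius-Schur indicator of $\chi_\lambda$ is
\[
\varepsilon(\chi_\lambda)=(-1)^{\lfloor (c_++c_-)/2\rfloor}.
\]
\end{corollary}

The proof is based on the method by which D. Liu and Z. Wang \cite{LW1} solved the Gan-Gross-Prasad problem for unipotent representations of $G_n$. They shorten a partition by a theta lift, and transport the Bessel and Fourier-Jacobi models along the lift by a see-saw identity. The same induction shows that the deepest nonzero model of a unipotent character deletes the first column of its partition. We extend this to all characters in Theorem \ref{descent}, and then follow the Galois action while the columns are deleted one at a time. An odd column corresponds to a Bessel model and contributes nothing. An even column corresponds to a Fourier-Jacobi model. It contributes $\delta_j$, together with a sign that comes from the Heisenberg group.

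The argument also applies to the subgroups of $G_n$ that contain $\SU_n(\F_q)$. This gives the second main result, in which $(\,\cdot\,,\cdot\,)_K$ denotes a quaternion algebra.

\begin{theorem}\label{main2}
Let $\SU_n(\F_q)\subset S\subset G_n$. Let $\varphi$ be an irreducible constituent of the restriction of $\chi=\chi_\lambda$ to $S$, and put $K=\Q(\varphi)$.

(i) If $p=2$, then $[\varphi]=\kappa\,[\HH_2\otimes K]$.

(ii) Let $p$ be odd. Put $q^*=(-1)^{(q-1)/2}q$, and define $e\in\{0,1\}$ by $(-1)^e=\theta^{(q+1)/2}$. If there is $g\in G_n$ with $\det g\in\beta^h\det(S)$ and $\chi(g)\neq0$, put $\Delta=\chi(g)^2/\theta$. Otherwise put $\Delta=1$. Then $\Delta\in K^\times$, and
\[
[\varphi]=e\,[\HH_p\otimes K]+[(\Delta,q^*)_K].
\]
\end{theorem}

In particular, all local indices of $\SU_n(\F_q)$ and $\mathrm{PSU}_n(\F_q)$ are given by Hilbert symbols. The square class of $\Delta$ can be read off from $\lambda$ without computing a character value, see \eqref{eps}. We identify a $(q+1)$-th root of unity $\alpha$ with the linear character of $G_n$ whose value at $g$ is $\alpha^k$ when $\det g=\beta^k$.

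\begin{corollary}\label{FS2}
In Theorem \ref{main2}, assume that $\varphi$ is real-valued. If $p=2$, then $\varepsilon(\varphi)=(-1)^\kappa$. If $p$ is odd and $\overline\chi=\chi\otimes\alpha$ with $\alpha$ trivial on $S$, then
\[
\varepsilon(\varphi)=\theta^{-1}\alpha^{h(q-1)/2}.
\]
\end{corollary}

We add a few remarks on the origin of the ingredients.
\begin{itemize}
\item For large odd $q$, the descents of characters of $G_n$ were determined in \cite{LW1, LW2, PW}, and Theorem \ref{descent} is not claimed as new. We include a proof because all $q$ are needed. The resulting multiplicity one statement is a form of N. Kawanaka's theorem on generalized Gelfand-Graev representations \cite{K}.
\item Proposition \ref{seesaw} is a finite analogue of a special case of a theorem of R. Gomez and C.-B. Zhu \cite{GZ}.
\item The use of a torus element that rescales the additive character goes back to \cite{Go, O2, P}. The passage to $\SU_n$ is in the spirit of \cite{T}.
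\end{itemize}

Section \ref{sec2} collects the facts we need on characters and Brauer classes. Section \ref{sec3} introduces the models and proves the descent theorem. Theorem \ref{main1} is proved in Section \ref{sec4}, and Theorem \ref{main2} in Section \ref{sec5}.

\section{Deligne-Lusztig characters and Brauer classes}\label{sec2}

\subsection{The characters of $G_n$}
We follow \cite{LS, TV}. Let $M_k=\{z\in\overline{\F}_q^\times : z^{(-q)^k}=z\}$, so that $M_1=G_1$. The character groups $\widehat M_k$ form a direct system under the duals of the norm maps. Fix an isomorphism of its limit with $\Omega$. Then $\widehat M_1$ is the group of $(q+1)$-th roots of unity, and $\beta$ is the generator of $M_1$ such that $\alpha(\beta)=\alpha$ for all $\alpha\in\widehat M_1$.

Let $\cR$ be the direct sum of the spaces of class functions of the groups $G_n$. Lusztig induction from $G_a\times G_b$ to $G_{a+b}$ makes $\cR$ a commutative ring. For an orbit $o$ of $x\mapsto x^{-q}$ on $\Omega$ and $k\geq1$, let $p_k(o)$ be the Deligne-Lusztig character of $G_{k|o|}$ attached to the torus $M_{k|o|}$ and to $x\in o$. Regarding the $p_k(o)$ as power sums identifies $\cR$ with a tensor product of rings of symmetric functions, one for each $o$. Under this identification
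\[
\chi_\lambda=\pm\prod_o s_{\lambda_o}(o),
\]
where $s_\mu$ is the Schur function. By adjunction, Lusztig restriction ${}^*R$ is the usual coproduct.

An element $\sigma\in\Gal(\Qb/\Q)$ acts on labels through its action on $\Omega$, and tensoring with $\alpha$ translates labels by $\alpha$. The central character of $\chi_\lambda$ takes the value $\prod_x x^{|\lambda_x|}=\prod_j\delta_j$ at $\beta$.

The unipotent characters are those whose label is supported at $x=1$. We denote them by $\pi_\mu$, with $\pi_{(n)}$ trivial. The degree of $s_\mu(\{1\})$ is obtained from the corresponding degree for $\mathrm{GL}_n$ by replacing $q$ with $-q$. Hence
\begin{equation}\label{sign}
\pi_\mu=(-1)^{\binom n2+\sum_i(i-1)\,{}^t\mu_i}\,s_\mu(\{1\}),\qquad n=|\mu|.
\end{equation}

Let $\ell(\mu)$ be the number of rows of $\mu$. Let $\bar\mu$ be $\mu$ without its first column, and put $\bar\lambda=(\overline{\lambda_x})_x$. Denote by $\cR^{\le r}$ the span of the $\chi_\lambda$ with $r_1=\sum_x\ell(\lambda_x)\le r$.

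\begin{lemma}\label{rows}
(i) Lusztig restriction maps $\cR^{\le r}$ into $\cR\otimes\cR^{\le r}$.

(ii) On unipotent elements, each $F\in\cR^{\le r}$ agrees with a linear combination of the $\pi_\mu$ with $\ell(\mu)\le r$.
\end{lemma}

\begin{proof}
Part (i) follows from the Littlewood-Richardson rule. On unipotent elements, $p_k(o)$ may be replaced by $p_{k|o|}(\{1\})$, so $s_\mu(o)$ may be replaced by the plethysm $s_\mu[p_{|o|}]$. This plethysm involves only Schur functions that occur in $s_\mu^{|o|}$. The number of rows is subadditive under products, which gives (ii).
\end{proof}

\subsection{Derivatives}
Let $\Gamma_r$ be the Gelfand-Graev character of $G_r$. It is supported on unipotent elements, and it is the sum of the $\chi_\lambda$ for which every $\lambda_x$ has at most one column \cite[Chapter 14]{DM}. For a class function $F$ on $G_n$ and $g\in G_{n-r}$, put
\[
\partial_rF(g)=\frac1{|G_r|}\sum_{v\in G_r}\overline{\Gamma_r(v)}\;{}^*R^{G_n}_{G_r\times G_{n-r}}F(v,g).
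\]
By Pieri's rule, $\partial_r\chi_\lambda=0$ if $r>r_1$, and $\partial_{r_1}\chi_\lambda=\pm\chi_{\bar\lambda}$. For unipotent characters, \eqref{sign} determines the sign:
\begin{equation}\label{der}
\partial_r\pi_\mu=(-1)^{(r+1)(n-r)}\pi_{\bar\mu}\qquad\text{if }\ell(\mu)=r,\ |\mu|=n.
\end{equation}

We also use the character formula for Lusztig restriction \cite[Proposition 12.2]{DM}. Let $L$ be a rational Levi subgroup of $G$, and let $su$ be the Jordan decomposition of a rational element of $L$. Then
\begin{equation}\label{char}
{}^*R^G_LF(su)={}^*R^{C_G(s)}_{C_L(s)}\big(F(s\,\cdot\,)\big)(u),
\end{equation}
and the right side depends only on the values $F(sv)$ with $v$ unipotent.

\subsection{Brauer classes}
Let $\varphi$ be an irreducible representation over $\Qb$ whose character takes values in $K$. For $\sigma\in\Gal(\Qb/K)$ there is a $\sigma$-semilinear bijection $J_\sigma$ of its space that commutes with the group. It is unique up to a scalar, and
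\[
J_\sigma J_\tau=c(\sigma,\tau)J_{\sigma\tau}
\]
defines a $2$-cocycle that represents $[\varphi]$. Throughout, $\Qb$ may be replaced by a large enough cyclotomic field. Conventions for $[\varphi]$ differ by a sign, which will not matter because all our classes have order at most $2$. Note that the cocycle of a family of semilinear bijections of a line is a coboundary.

\section{Weil representations and the see-saw argument}\label{sec3}

Put $E=\F_{q^2}$. Fix a nontrivial character $\psi$ of $\{c\in E:c+\bar c=0\}$, and put $\psi_E(z)=\psi(z-\bar z)$. Hermitian forms are nondegenerate and linear in the first variable. The Heisenberg group of a Hermitian space $V$ is
\[
\cH(V)=\{(v,c)\in V\times E : c+\bar c+\langle v,v\rangle=0\},
\]
with product $(v,c)(v',c')=(v+v',c+c'-\langle v',v\rangle)$. We use the following results of P. G\'erardin \cite[Theorems 3.3 and 4.9.2]{Ger}, which hold in every characteristic. The irreducible representation of $\cH(V)$ with central character $\psi$ extends to a representation $\omega_V$ of $\UU(V)\ltimes\cH(V)$ such that
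\begin{equation}\label{weil}
\mathrm{tr}\,\omega_V(g)=(-1)^{\dim V}(-q)^{\dim\ker(g-1)},\qquad g\in\UU(V).
\end{equation}
This trace never vanishes, so it determines the extension. It follows that $\omega_{V\perp V'}$ restricts to $\omega_V\otimes\omega_{V'}$. If $X\subset V$ is totally isotropic, then the vectors fixed by all $(x,0)$ with $x\in X$ form the representation $\omega_{X^\perp/X}$, and the stabilizer of $X$ acts on them through $\UU(X^\perp/X)$.

\subsection{Bessel and Fourier-Jacobi models}
Let $e,e^*\in V$ be isotropic with $\langle e,e^*\rangle=1$, and let $V^{(1)}=\{e,e^*\}^\perp$. The unipotent radical $N_e$ of the stabilizer of $e$ is identified with $\cH(V^{(1)})$, where $(v,c)$ sends $e^*$ to $e^*+v+ce$. A vector $x\in V^{(1)}$ defines a character $\psi_x(v,c)=\psi_E(\langle v,x\rangle)$ of $N_e$.

Let $1\le r\le\dim V$ and $k=\lfloor r/2\rfloor$. A \emph{datum of length $r$} consists of mutually orthogonal hyperbolic pairs $(e_i,e_i^*)$ for $1\le i\le k$, together with a vector $w$ of norm $1$ orthogonal to them if $r$ is odd. By Witt's theorem, all data of length $r$ are conjugate. Let $V'$ be the orthogonal complement of the datum. Put $N=N_{e_1}\cdots N_{e_k}$, where $N_{e_i}$ is formed in the orthogonal complement of the first $i-1$ pairs.

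Define a representation $\nu_r$ of $N\rtimes\UU(V')$ as follows. For $i<k$, the group $N_{e_i}$ acts by $\psi_{e_{i+1}}$. If $r$ is odd, then $N_{e_k}$ acts by $\psi_w$ and $\UU(V')$ acts trivially. If $r$ is even, then $N_{e_k}\rtimes\UU(V')$ acts by $\omega_{V'}$. These are the Bessel and the Fourier-Jacobi cases. For a representation $\pi$ of $\UU(V)$, put
\[
D_r\pi=\Hom_N(\nu_r,\pi),
\]
a representation of $\UU(V')$. In particular $D_1$ is restriction. We set $D_r=0$ if $r>\dim V$.

\subsection{The see-saw identity}
For a representation $\pi$ of $\UU(W)$, its theta lift to $\UU(V)$ is
\[
\Theta_{W,V}(\pi)=\Hom_{\UU(W)}(\pi,\omega_{V\otimes W}).
\]

\begin{proposition}\label{seesaw}
Let $1\le r<\dim V$. Let $V'\subset V$ and $W'\subset W$ be the complements of data of lengths $r+1$ and $r$. Then
\[
D_{r+1}\Theta_{W,V}(\pi)\cong\Theta_{W',V'}(D_r\pi),
\]
where the right side is $0$ if $\dim W<r$.
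\end{proposition}

\begin{proof}
Write $\omega=\omega_{V\otimes W}$ and $e=e_1$. For $y\in W$, let $\omega[y]$ be the subspace on which $(e\otimes u,0)$ acts by $\psi_E(\langle u,y\rangle)$ for all $u\in W$. Then $\omega=\bigoplus_y\omega[y]$, and $\UU(W)$ permutes the summands. The element $(e^*\otimes y,0)$ carries $\omega[0]=\omega_{V^{(1)}\otimes W}$ onto $\omega[y]$, compatibly with $\UU(V^{(1)})$ and with the stabilizer of $y$. The group $N_e$ acts trivially on $\omega[0]$, and
\[
\big((e^*+v+ce)\otimes y,\,0\big)=(e^*\otimes y,0)\,\big(v\otimes y,\,c\langle y,y\rangle\big)\,(ce\otimes y,0).
\]
Therefore
\begin{equation}\label{mixed}
(v,c)\in N_e\ \text{ acts on }\ \omega[y]\cong\omega_{V^{(1)}\otimes W}\ \text{ as }\ (v\otimes y,\,c\langle y,y\rangle).
\end{equation}

We prove the following claim by induction on $r$. The space $D_{r+1}\omega$, formed with respect to $\UU(V)$, is induced to $\UU(W)$ from a subspace isomorphic to $\nu_r\otimes\omega_{V'\otimes W'}$. This subspace comes from $\omega[y_1]$, where $y_1$ is the first vector of the datum in $W$. If $W$ has no datum of length $r$, then $D_{r+1}\omega=0$. The proposition follows from the claim by Frobenius reciprocity, since $\nu_r$ is irreducible on the unipotent group.

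Let $r=1$, so that $V'=V^{(1)}$. Comparing central characters in \eqref{mixed}, we see that only the vectors $y$ of norm $1$ contribute. They form a single orbit. For such $y$ we have $\omega[y]=\omega_{V'}\otimes\omega_{V'\otimes y^\perp}$, with $N_e$ acting on the first factor. This proves the claim for $r=1$.

Let $r\geq2$. Then $N_e$ must act by $\psi_x$, where $x=w$ if $r=2$ and $x=e_2$ if $r>2$. By \eqref{mixed}, only the nonzero isotropic vectors $y$ contribute, and again they form a single orbit. Fix such a vector $y$, complete it to a hyperbolic pair, and let $W^{(1)}$ be the complement. Now apply \eqref{mixed} to $\omega_{V^{(1)}\otimes W}$, with the roles of the two spaces exchanged. It shows that the $\psi_x$-eigenspace of $N_e$ in $\omega[y]$ is $\omega_{V^{(1)}\otimes W^{(1)}}$, and that $(u,c)\in N_y$ acts on it as $(x\otimes u,c\langle x,x\rangle)$.

If $r=2$, this eigenspace is $\omega_{w\otimes W^{(1)}}\otimes\omega_{V'\otimes W^{(1)}}=\nu_2\otimes\omega_{V'\otimes W'}$, as required. If $r>2$, apply the claim for $r-2$ to the pair $(V^{(1)},W^{(1)})$. Its inducing subspace comes from $\omega_{V^{(1)}\otimes W^{(1)}}[y_2]$, where $y_2$ is the first vector of the datum in $W^{(1)}$. On that summand $(u,c)\in N_y$ acts as $(e_2\otimes u,0)$, that is, by $\psi_{y_2}$. This produces $\nu_r$, and the claim follows.
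\end{proof}

\subsection{Theta lifts of unipotent characters}
Following \cite{AMR}, two partitions $a$ and $a'$ are called \emph{$2$-transverse} if $|a_i-a'_i|\le1$ for all $i$, and each positive integer occurs an even number of times among the $a_i$ for which $a_i=a_i'$. Write $\Theta_n$ for the theta lift to $G_n$.

\begin{proposition}\label{amr}
For every $q$, the lift $\Theta_n(\pi_{\mu'})$ is the sum of the $\pi_\mu$ such that $|\mu|=n$ and ${}^t\mu$, ${}^t\mu'$ are $2$-transverse.
\end{proposition}

\begin{proof}
For large odd $q$ this is proved in \cite{AM, AMR}; see \cite[\S3.2]{LW1} for this formulation.

A conjugacy class of $G_n\times G_m$ is given by two partition-valued functions $a,a'$ on the orbits $o$ of $z\mapsto z^{-q}$ on $\overline\F_q^\times$. Call the multiset of nontrivial triples $(|o|,a_o,a'_{o^{-1}})$ its type. The number of classes of a given type is a polynomial in $q$. The centralizer order, the value of \eqref{weil} on $V\otimes W$, and the value of $\pi_\mu\otimes\pi_{\mu'}$ are also polynomials in $q$ that depend only on the type. For the last of these we use Ennola duality \cite{K}. Hence the multiplicity of $\pi_\mu$ in $\Theta_n(\pi_{\mu'})$ is a rational function of $q$ that does not depend on $p$. The same holds for $\dim\Theta_n(\pi_{\mu'})$, if the eigenvalue $1$ is recorded separately in the type. So the formulas for the multiplicities and for the dimension extend from large odd $q$ to all $q$. Together they give the proposition.
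\end{proof}

\subsection{The first descent}
We begin with the unipotent case, using the induction of \cite{LW1}.

\begin{proposition}\label{unip}
If $\ell(\mu)<r$, then $D_r\pi_\mu=0$. If $\ell(\mu)=r$, then $D_r\pi_\mu=\pi_{\bar\mu}$.
\end{proposition}

\begin{proof}
We may assume $2\le r\le n=|\mu|$, as the case $r=1$ concerns the trivial character. We use induction on $n$ and, for fixed $n$, descending induction on $\mu_1$.

Let $\mu_*$ be $\mu$ without its first row. Let $X$ be the set of partitions $\eta$ of $n$ such that ${}^t\eta$ and ${}^t\mu_*$ are $2$-transverse. Then $\mu\in X$. Each $\eta\in X$ satisfies ${}^t\eta_i\le({}^t\mu_*)_i+1$ for all $i$. Hence $\ell(\eta)\le\ell(\mu)$, and $\eta_1>\mu_1$ unless $\eta=\mu$. By Propositions \ref{seesaw} and \ref{amr},
\begin{equation}\label{step}
\sum_{\eta\in X}D_r\pi_\eta=\Theta_{n-r}(D_{r-1}\pi_{\mu_*}).
\end{equation}
If $\ell(\mu)<r$, then the right side vanishes by induction, and so does $D_r\pi_\mu$.

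Let $\ell(\mu)=r$. The right side of \eqref{step} is then $\Theta_{n-r}(\pi_{\overline{\mu_*}})$, whose constituents have at most $r$ rows. If $\eta$ has $r$ rows, then the first columns of $\eta$ and $\mu_*$ have the different lengths $r$ and $r-1$. So deleting them does not affect $2$-transversality, and
\[
\Theta_{n-r}(\pi_{\overline{\mu_*}})=\sum_{\eta\in X,\ \ell(\eta)=r}\pi_{\bar\eta}.
\]
By induction the terms with $\eta\neq\mu$ cancel in \eqref{step}. What remains is $D_r\pi_\mu=\pi_{\bar\mu}$.
\end{proof}

\begin{theorem}\label{descent}
For every $q$ and every label $\lambda$, one has $D_{r_1}\chi_\lambda=\chi_{\bar\lambda}$.
\end{theorem}

\begin{proof}
Put $r=r_1$ and $m=n-r$. Extend $D_r$ linearly to class functions, so that
\[
D_rF(g)=\frac1{|N|}\sum_{z\in N}F(gz)\,\overline{\mathrm{tr}\,\nu_r(gz)},\qquad g\in G_m .
\]
We shall prove that
\begin{equation}\label{Dd}
D_rF=(-1)^{(r+1)m}\,\partial_rF\qquad\text{for all }F\in\cR^{\le r}\text{ on }G_n.
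\end{equation}
This gives $D_r\chi_\lambda=\pm\chi_{\bar\lambda}$, and the sign is $+$ because $D_r\chi_\lambda$ is a representation.

At a unipotent element, both sides of \eqref{Dd} depend only on the values of $F$ on unipotent elements. By Lemma \ref{rows} (ii), we may then assume that $F=\pi_\mu$ with $\ell(\mu)\le r$. So \eqref{Dd} holds at unipotent elements, for every $m$, by Proposition \ref{unip} and \eqref{der}.

Now let $g=su\in G_m=\UU(V')$ be arbitrary. Write $V'=V''\perp\ker(s-1)$ and $m_1=\dim\ker(s-1)$, and decompose $g=(g'',u_1)$ accordingly. Define a class function on $G_{r+m_1}$ by
\[
F'={}^*R^{G_n}_{\UU(V'')\times G_{r+m_1}}F(g'',\,\cdot\,).
\]
It lies in $\cR^{\le r}$ by Lemma \ref{rows} (i). The centralizer of $s$ in $G_n$ is contained in $\UU(V'')\times G_{r+m_1}$. Hence \eqref{char} gives $F'(v)=F(g''v)$ for unipotent $v$. Since $\Gamma_r$ is supported on unipotent elements, \eqref{char} also gives
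\[
\partial_rF(g)=\partial_rF'(u_1).
\]

On the other hand, $N$ is a $p$-group. So the semisimple part of any element of $gN$ is $N$-conjugate to $s$, and the elements with semisimple part $s$ form the set $gC_N(s)$. The average that defines $D_rF(g)$ may therefore be taken over $C_N(s)$. This is the group $N$ for the same datum in $G_{r+m_1}$. If $r$ is even, then $\mathrm{tr}\,\nu_r$ acquires the extra factor $\mathrm{tr}\,\omega_{V''}(g'')=(-1)^{m-m_1}$. If $r$ is odd, there is no extra factor. In both cases
\[
D_rF(g)=(-1)^{(r+1)(m-m_1)}D_rF'(u_1).
\]
Applying the unipotent case of \eqref{Dd} to $F'$ completes the proof.
\end{proof}

\section{The Schur index problem}\label{sec4}

Fix $\chi=\chi_\lambda$. We use the same letter for a representation over $\Qb$ that affords it.

\subsection{A model with multiplicity one}
Write $V=V_1\perp V_2\perp\cdots$ with $\dim V_j=r_j$, and let $V_{>j}$ be the sum of the $V_i$ with $i>j$. Choose a datum spanning $V_j$, and regard it as a datum in $V_j\perp V_{>j}$. It defines a group $N_j$ and a representation $\nu^{(j)}$ of $N_j\rtimes\UU(V_{>j})$. Put
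\[
H=N_1N_2\cdots,\qquad \rho=\bigotimes_j\nu^{(j)},
\]
where $H$ acts on $\nu^{(j)}$ through its quotient $N_jN_{j+1}\cdots$. The group $H$ is unipotent, so it lies in $\SU_n(\F_q)$. By Theorem \ref{descent}, the space
\[
M=\Hom_H(\rho,\chi)=\cdots D_{r_2}D_{r_1}\chi
\]
has dimension one.

The scalars of norm $1$ on $V_j$ normalize $N_j$. We extend $\nu^{(j)}$ to them by letting the center of $\UU(V_j\perp V_{>j})$ act trivially. If $r_j$ is even, this means that the scalar $z$ on $V_j$ acts as $\omega_{V_{>j}}(z^{-1})$. Comparing the central characters of two successive descents, we find that
\begin{equation}\label{scalar}
\text{the scalar $\beta$ on $V_j$ acts on $M$ by $\delta_j$.}
\end{equation}
Note also that
\begin{equation}\label{kappa}
\kappa\equiv\sum_{r_j\text{ even}}\dim V_{>j}\pmod 2.
\end{equation}

\subsection{Rationality of the Weil representation}
Suppose for the moment that $p$ is odd. The elements of $E^\times$ with norm in $\F_p^\times$ form a cyclic group of order $(p-1)(q+1)$. Choose a generator $\xi$ with $\xi^{p-1}=\beta$. Then $a=\xi\bar\xi$ generates $\F_p^\times$. Let $L=\Q(\zeta_p)$, and let $\sigma_0\in\Gal(L/\Q)$ send $\zeta_p$ to $\zeta_p^a$.

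\begin{lemma}\label{heis}
Let $W$ be a Hermitian space of dimension $m$.

(i) If $p=2$, then $\omega_W$ has a rational character, and $[\omega_W]=m[\HH_2]$.

(ii) If $p$ is odd, then $\omega_W$ can be realized over $L$. There is a $\sigma_0$-semilinear bijection $B$ of this $L$-form that commutes with $\UU(W)$ and satisfies
\[
B\,\omega_W(v,c)\,B^{-1}=\omega_W(\bar\xi v,ac),\qquad B^{p-1}=(-1)^m\omega_W(\beta^{-1}).
\]
\end{lemma}

\begin{proof}
(i) The character $\psi$ and the trace \eqref{weil} are rational, and they determine $\omega_W$. So its character is rational. Its class can be computed on $\cH(W)$, where it remains irreducible, and is additive in orthogonal sums. Let $m=1$. Then $\cH(W)/\ker\psi$ is an extraspecial $2$-group with squaring map $v\mapsto\psi(\langle v,v\rangle)$. Since $\sum_v\psi(\langle v,v\rangle)=-q$, this group is a central product of one quaternion group and dihedral groups. Its faithful irreducible character has class $[\HH_2]$.

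(ii) The representation of $\cH(W)$ is induced from a character of order $p$, so it is defined over $L$. For $g\in\UU(W)$, the operator $\omega_W(g)$ is a scalar multiple of an $L$-rational intertwiner. Its trace is a nonzero rational number, so it is itself $L$-rational.

The conjugate of $\omega_W$ by $\sigma_0$ and its pullback under $(v,c)\mapsto(\bar\xi v,ac)$ have the same central character and the same trace on $\UU(W)$. They are therefore isomorphic. This gives an operator $B$ with all the stated properties except the formula for $B^{p-1}$. It is determined up to $L^\times$ by its action on $\cH(W)$. Taking tensor products, we may assume $m=1$.

By Schur's lemma $B^{p-1}=c_0\,\omega_W(\beta^{-1})$ with $c_0\in L^\times$. As $B$ commutes with both operators, $c_0\in\Q^\times$. By \eqref{weil}, the restriction of $\omega_W$ to $G_1$ is the sum of the $q$ nontrivial characters. Thus $\det\omega_W(\beta^{-1})=-1$. The determinant of $B^{p-1}$ is a norm from $L$, so $-c_0^q$ is a norm. Since $p-1$ divides $q-1$, it follows that $-c_0$ is a norm. After rescaling $B$ we have $c_0=-1$.
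\end{proof}

\subsection{The cocycle}
Let $\SU_n(\F_q)\subset S\subset G_n$. Since $G_n/S$ is cyclic, $\chi|_S$ is multiplicity free. Its constituents are conjugate under $G_n$, so they have the same field $K$ and the same Brauer class. We take for $\varphi$ the unique constituent with $\Hom_H(\rho,\varphi)\neq0$. Every element of $M$ then has its image in the space of $\varphi$.

For $\sigma\in\Gal(\Qb/K)$, both $\chi$ and ${}^\sigma\chi$ lie over $\varphi$. Hence ${}^\sigma\chi=\chi\otimes\alpha_\sigma$ for some $\alpha_\sigma$ trivial on $S$. Choose a $\sigma$-semilinear bijection $J_\sigma$ of the space of $\chi$ such that
\begin{equation}\label{J}
J_\sigma\chi(g)J_\sigma^{-1}=\alpha_\sigma(g)\chi(g),\qquad g\in G_n .
\end{equation}
It commutes with $S$ and preserves the space of $\varphi$. On that space $J_\sigma J_\tau=c(\sigma,\tau)J_{\sigma\tau}$, and $c$ represents $[\varphi]$.

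\begin{proposition}\label{even}
If $p=2$, then $[\varphi]=\kappa\,[\HH_2\otimes K]$.
\end{proposition}

\begin{proof}
The characters $\psi_x$ take the values $\pm1$. By Lemma \ref{heis} (i) and \eqref{kappa}, there are $\sigma$-semilinear bijections $A_\sigma$ of $\rho$ that commute with $H$ and whose cocycle represents $\kappa[\HH_2\otimes K]$. The maps $\phi\mapsto J_\sigma\phi A_\sigma^{-1}$ are semilinear bijections of the line $M$. So the two cocycles are cohomologous.
\end{proof}

Now let $p$ be odd. Define $t\in G_n$ on each $V_j$, in terms of its datum, by
\[
\begin{array}{lll}
te_i=a^{k+1-i}e_i,& tw=w,&\text{if }r_j=2k+1,\\[2pt]
te_i=a^{k-i}\xi e_i,&&\text{if }r_j=2k,
\end{array}
\]
with the $e_i^*$ scaled so that $t$ is unitary. Put $b=(q-1)/(p-1)$. Then
\begin{equation}\label{det}
\det t=(\xi/\bar\xi)^h=\beta^{-bh}.
\end{equation}
The element $t^{p-1}$ is the scalar $\beta$ on the spaces $V_j$ of even dimension, and the identity on the others.

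\begin{lemma}\label{A}
The representation $\rho$ has an $L$-form with a $\sigma_0$-semilinear bijection $A$ such that $A\rho(z)A^{-1}=\rho(tzt^{-1})$ for $z\in H$, and
\[
\chi(t^{p-1})\,\phi\,A^{-(p-1)}=\theta\,\phi\qquad\text{for }\phi\in M .
\]
\end{lemma}

\begin{proof}
Suppose that a unitary map scales a vector $e$ by $\eta$, preserves the line through $e^*$, and acts on $\{e,e^*\}^\perp$ by $g$. Then it conjugates $(v,c)\in N_e$ to $(\bar\eta gv,\eta\bar\eta c)$. Hence conjugation by $t$ raises each character $\psi_x$ that occurs in $\rho$ to the power $a$. For even $r_j$, it acts on the last factor $\cH(V_{>j})$ of $N_j$ by $(v,c)\mapsto(\bar\xi t_{>j}v,ac)$, where $t_{>j}$ is the restriction of $t$ to $V_{>j}$.

For odd $r_j$, let $A_j$ be $\sigma_0$ acting on $L$. For even $r_j$, let $A_j=\omega_{V_{>j}}(t_{>j})B$, with $B$ as in Lemma \ref{heis} (ii). Then $A=\bigotimes_jA_j$ has the first property. For even $r_j$,
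\[
A_j^{p-1}=(-1)^{\dim V_{>j}}\,\omega_{V_{>j}}(\beta^{-1}t_{>j}^{p-1}).
\]
So $A^{p-1}=(-1)^\kappa\rho(t^{p-1})$ by \eqref{kappa}. The second property now follows from \eqref{scalar}.
\end{proof}

For $\sigma\in\Gal(\Qb/\Q)$, define $k_\sigma\in\{0,\ldots,p-2\}$ by $\sigma|_L=\sigma_0^{k_\sigma}$, and put
\[
\gamma(\sigma,\tau)=\frac{k_\sigma+k_\tau-k_{\sigma\tau}}{p-1}\in\{0,1\}.
\]

\begin{proposition}\label{odd}
If $p$ is odd, then $-[\varphi]$ is represented by the cocycle
\[
(\sigma,\tau)\longmapsto\alpha_\sigma^{-bhk_\tau}\,\theta^{\gamma(\sigma,\tau)}
\]
on $\Gal(\Qb/K)$. Moreover, the space of $\varphi$ is stable under $t^{p-1}$ and under $t^{k_\sigma}$ for all $\sigma\in\Gal(\Qb/K)$.
\end{proposition}

\begin{proof}
Let $A_\sigma$ be the $\sigma$-semilinear extension of $A^{k_\sigma}$ to $\Qb$. For $\phi\in M$, put
\[
C_\sigma\phi=\chi(t^{k_\sigma})\,J_\sigma\,\phi\,A_\sigma^{-1}.
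\]
Since $J_\sigma$ commutes with $H$, Lemma \ref{A} shows that $C_\sigma\phi\in M$. Thus $C_\sigma$ is a $\sigma$-semilinear bijection of the line $M$. The nonzero elements of $M$ have their images in the space of $\varphi$, and $G_n$ permutes the constituents of $\chi|_S$. Together with the second formula of Lemma \ref{A}, this gives the last assertion.

By \eqref{J} and \eqref{det}, we have $J_\sigma\chi(t^{k_\tau})=\alpha_\sigma^{-bhk_\tau}\chi(t^{k_\tau})J_\sigma$. Also $A_\sigma A_\tau=A^{(p-1)\gamma(\sigma,\tau)}A_{\sigma\tau}$. Using Lemma \ref{A} once more, we obtain
\[
C_\sigma C_\tau=c(\sigma,\tau)\,\alpha_\sigma^{-bhk_\tau}\,\theta^{\gamma(\sigma,\tau)}\,C_{\sigma\tau}.
\]
The scalar on the right is a coboundary because $\dim M=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $S=G_n$, so that $\varphi=\chi$ and $\alpha_\sigma=1$. The field $K$ is the fixed field of the stabilizer of $\lambda$. Hence it contains the $\delta_j$, it is unramified at $p$, and its residue degree at $p$ is $d$.

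Let $p=2$. The formula for $[\chi]$ is Proposition \ref{even}. The algebra $\HH_2\otimes K$ ramifies at the real places, and at the places above $2$ when $d$ is odd. If $K$ is real, then the $\delta_j$ are real roots of unity of odd order, so $\theta=(-1)^\kappa$. This gives (i) and (iii).

Let $p$ be odd. The cocycle $\theta^\gamma$ of Proposition \ref{odd} is the standard cocycle of the cyclic algebra $(K(\zeta_p)/K,\theta)$. At a finite place $v\nmid p$, the extension is unramified and $\theta$ is a unit, so the algebra splits. At a real place it splits if and only if $\theta>0$. At $v\mid p$, the extension is totally and tamely ramified of degree $p-1$, so a unit is a norm if and only if its residue is a $(p-1)$-th power. The local index is therefore the order of $\theta^{(p^d-1)/(p-1)}$. This order divides both $p-1$ and $q+1$, so it is at most $2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{FS1}]
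By Theorem \ref{main1} (i), we have $\varepsilon(\chi)=\theta$. Put $a={}^t\lambda_1$ and $a'={}^t\lambda_{-1}$, with $a'$ empty if $p=2$. Since $\lambda_{x^{-1}}=\lambda_x$ for all $x$,
\[
r_j\equiv a_j+a'_j\pmod2,\qquad\delta_j=(-1)^{a'_j}.
\]
For a sequence $y$, put $\kappa(y)=\sum_{i<j}(1+y_i)y_j$. Modulo $2$, the exponent of $-1$ in $\theta$ is
\[
\kappa(a+a')+\sum_j(1+a_j+a_j')a_j'\equiv\kappa(a)+\kappa(a')+|a|\,|a'|.
\]
Removing a domino from a partition $y$ either lowers one part by $2$, or lowers two equal adjacent parts by $1$ each. Neither operation changes the parity of $\kappa(y)$. For the staircase $(k,k-1,\ldots,1)$ of size $c$, induction on $k$ gives $\kappa\equiv\binom c2$. So the exponent is congruent to
\[
\binom{c_+}2+\binom{c_-}2+c_+c_-=\binom{c_++c_-}2\equiv\Big\lfloor\frac{c_++c_-}2\Big\rfloor .\qedhere
\]
\end{proof}

\section{Generalization to special unitary groups}\label{sec5}

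We keep the notation of Section \ref{sec4}. Theorem \ref{main2} (i) and the case $p=2$ of Corollary \ref{FS2} follow from Proposition \ref{even}. So assume that $p$ is odd. Our task is to split the cocycle of Proposition \ref{odd} into two quaternion algebras.

Let $\sigma\in\Gal(\Qb/K)$. Conjugation by $\sigma$ replaces $\delta_j$ by $\sigma(\delta_j)$, while tensoring with $\alpha_\sigma$ replaces it by $\delta_j\alpha_\sigma^{r_j}$. Therefore $\sigma(\theta)=\theta\alpha_\sigma^{2h}$. Fix a square root $u$ of $\theta$. Then
\begin{equation}\label{eps}
\epsilon_\sigma=\sigma(u)\,u^{-1}\alpha_\sigma^{-h}\in\{\pm1\}.
\end{equation}
These signs are determined by the action of $\sigma$ on the label $\lambda$ and the choice of $\alpha_\sigma$.

\begin{lemma}\label{split}
The class $[\varphi]$ is represented by the $\{\pm1\}$-valued cocycle
\[
(\sigma,\tau)\longmapsto\epsilon_\sigma^{bk_\tau}\,(-1)^{e\gamma(\sigma,\tau)}.
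\]
\end{lemma}

\begin{proof}
The coboundary of $\sigma\mapsto u^{bk_\sigma}$ is
\[
u^{bk_\sigma}\sigma(u)^{bk_\tau}u^{-bk_{\sigma\tau}}=\big(\sigma(u)/u\big)^{bk_\tau}u^{(q-1)\gamma(\sigma,\tau)}.
\]
Multiply the cocycle of Proposition \ref{odd} by it, and use $\theta u^{q-1}=\theta^{(q+1)/2}=(-1)^e$. This gives the stated cocycle. It represents $-[\varphi]$, which equals $[\varphi]$ because the values are $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} (ii)]
The cocycle $(-1)^\gamma$ defines the cyclic algebra $(L/\Q,-1)$. This algebra splits at all finite places other than $p$, and it ramifies at $\infty$. So its class is $[\HH_p]$, which accounts for the first term of the formula.

Since $b\equiv f\pmod2$, the map $\tau\mapsto(-1)^{bk_\tau}$ is the quadratic character attached to $\sqrt{q^*}$. Suppose that there is an element $g$ as in the theorem. Then $\sigma(\chi(g))=\alpha_\sigma^h\chi(g)$, so
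\[
\sigma\big(\chi(g)/u\big)=\epsilon_\sigma\,\chi(g)/u .
\]
Hence $\Delta=(\chi(g)/u)^2$ lies in $K^\times$, and $\epsilon$ is the quadratic character attached to $\sqrt\Delta$. The cocycle $\epsilon_\sigma^{bk_\tau}$ is the cup product of these two characters, so it represents $(\Delta,q^*)_K$.

Suppose now that there is no such $g$. It suffices to show that $bk_\tau$ is even for all $\tau\in\Gal(\Qb/K)$. By Proposition \ref{odd}, the elements $t^{k_\tau}$ and $t^{p-1}$ stabilize the space of $\varphi$. Their determinants are $\beta^{-bhk_\tau}$ and $\beta^{2h}$. If $bk_\tau$ were odd, then some element $g_0$ with determinant $\beta^h$ would stabilize that space. As $\chi|_S$ is multiplicity free, the linear span of $\chi(S)$ contains the operator equal to $\chi(g_0)^{-1}$ on the space of $\varphi$ and to $0$ on the other constituents. Its product with $\chi(g_0)$ has trace $\varphi(1)\neq0$. So $\chi$ would not vanish identically on $g_0S$, contrary to our assumption.
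\end{proof}

\begin{proof}[Proof of Corollary \ref{FS2}]
Let $\iota$ be complex conjugation. The indicator is the value at $(\iota,\iota)$ of the cocycle in Lemma \ref{split}. We may take $\alpha_\iota=\alpha$. Then
\[
bk_\iota=\frac{q-1}2,\qquad \gamma(\iota,\iota)=1,\qquad \epsilon_\iota=\epsilon_\iota^{-1}=\theta\alpha^h .
\]
Therefore $\varepsilon(\varphi)=(\theta\alpha^h)^{(q-1)/2}\,\theta^{(q+1)/2}=\theta^{-1}\alpha^{h(q-1)/2}$.
\end{proof}

For $G_n$, only the places above $p$ and $\infty$ can ramify. The next example shows how other primes appear for the special unitary groups.

\begin{ex}
Let $q=7$, $n=2$ and $S=\SU_2(\F_7)\cong\mathrm{SL}_2(\F_7)$. Let $x$ have order $48$, and let $\lambda$ assign the partition $(1)$ to $x$ and to $x^{-7}$. Then $\varphi$ is the faithful rational character of degree $8$. Here $h=1$ and $\theta=x^{-6}$, so $e=1$. The torus $M_2$ contains an element $g$ with $\det g=\beta$ and $\chi(g)=x+x^{-7}$. Thus $\Delta=(x^4+x^{-4})^2=3$. The algebra $(3,-7)_\Q$ ramifies at $3$ and $7$, so
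\[
[\varphi]=[\HH_7]+[(3,-7)_\Q]=[\HH_3],
\]
in agreement with the known decomposition of the rational group algebra of $\mathrm{SL}_2(\F_7)$ \cite{J}.
\end{ex}

\begin{thebibliography}{AMR}

\bibitem[AM]{AM}
J. Adams, A. Moy, {\it Unipotent representations and reductive dual pairs over finite fields}, Trans. Amer. Math. Soc. {\bf 340} (1993), 309--321.

\bibitem[AMR]{AMR}
A.-M. Aubert, J. Michel, R. Rouquier, {\it Correspondance de Howe pour les groupes r\'eductifs sur les corps finis}, Duke Math. J. {\bf 83} (1996), 353--397.

\bibitem[DM]{DM}
F. Digne, J. Michel, {\it Representations of finite groups of Lie type}, London Math. Soc. Student Texts {\bf 21}, Cambridge Univ. Press, 1991.

\bibitem[FV]{FV}
J. Fulman, C. R. Vinroot, {\it Generating functions for real character degree sums of finite general linear and unitary groups}, J. Algebraic Combin. {\bf 40} (2014), 387--416.

\bibitem[Ger]{Ger}
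P. G\'erardin, {\it Weil representations associated to finite fields}, J. Algebra {\bf 46} (1977), 54--101.

\bibitem[GZ]{GZ}
R. Gomez, C.-B. Zhu, {\it Local theta lifting of generalized Whittaker models associated to nilpotent orbits}, Geom. Funct. Anal. {\bf 24} (2014), 796--853.

\bibitem[Go]{Go}
R. Gow, {\it Schur indices of some groups of Lie type}, J. Algebra {\bf 42} (1976), 102--120.

\bibitem[J]{J}
G. J. Janusz, {\it Simple components of $\Q[\mathrm{SL}(2,q)]$}, Comm. Algebra {\bf 1} (1974), 1--22.

\bibitem[K]{K}
N. Kawanaka, {\it Generalized Gelfand-Graev representations and Ennola duality}, Algebraic groups and related topics, Adv. Stud. Pure Math. {\bf 6} (1985), 175--206.

\bibitem[LW1]{LW1}
D. Liu, Z. Wang, {\it On the Gan-Gross-Prasad problem for finite unitary groups}, arXiv preprint, 2019.

\bibitem[LW2]{LW2}
\bysame, {\it Descents of unipotent representations of finite unitary groups}, Trans. Amer. Math. Soc. {\bf 373} (2020), 4223--4253.

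\bibitem[L]{L}
G. Lusztig, {\it Rationality properties of unipotent representations}, J. Algebra {\bf 258} (2002), 1--22.

\bibitem[LS]{LS}
G. Lusztig, B. Srinivasan, {\it The characters of the finite unitary groups}, J. Algebra {\bf 49} (1977), 167--171.

\bibitem[O1]{O1}
Z. Ohmori, {\it The Schur indices of the cuspidal unipotent characters of the finite unitary groups}, Proc. Japan Acad. Ser. A {\bf 72} (1996), 111--113.

\bibitem[O2]{O2}
\bysame, {\it On a Zelevinsky theorem and the Schur indices of the finite unitary groups}, J. Math. Sci. Univ. Tokyo {\bf 4} (1997), 417--433.

\bibitem[PW]{PW}
Z. Peng, Z. Wang, {\it Wavefront sets and descent method for finite unitary groups}, arXiv preprint.

\bibitem[P]{P}
D. Prasad, {\it On the self-dual representations of finite groups of Lie type}, J. Algebra {\bf 210} (1998), 298--310.

\bibitem[SFV]{SFV}
A. A. Schaeffer Fry, C. R. Vinroot, {\it Fields of character values for finite special unitary groups}, Pacific J. Math. {\bf 300} (2019), 473--489.

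\bibitem[SV]{SV}
B. Srinivasan, C. R. Vinroot, {\it Semisimple symplectic characters of finite unitary groups}, J. Algebra {\bf 351} (2012), 459--466.

\bibitem[TV]{TV}
N. Thiem, C. R. Vinroot, {\it On the characteristic map of finite unitary groups}, Adv. Math. {\bf 210} (2007), 707--732.

\bibitem[T]{T}
A. Turull, {\it The Schur indices of the irreducible characters of the special linear groups}, J. Algebra {\bf 235} (2001), 275--314.

\bibitem[Z]{Z}
A. V. Zelevinsky, {\it Representations of finite classical groups. A Hopf algebra approach}, Lecture Notes in Math. {\bf 869}, Springer-Verlag, 1981.

\end{thebibliography}
\end{document}
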